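\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cC}{\mathcal{C}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\fg}{\mathfrak{g}}
\newcommand*{\fs}{\mathfrak{s}}
\newcommand*{\fm}{\mathfrak{m}}
\newcommand*{\dR}{{\rm dR}}
\newcommand*{\rihi}{{\rm rihi}}
\newcommand*{\SL}{{\rm SL}}
\DeclareMathOperator{\Zcl}{Zcl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\head}[1]{\medbreak\noindent{\bf #1}\ }
\newcommand{\step}[1]{\smallbreak\noindent{\it #1}\ }

\begin{document}

\title[Ax-Schanuel and the Riemann-Hilbert correspondence]
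{Ax-Schanuel and the Riemann-Hilbert correspondence in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus $g\ge 2$.
This note proves a sharp Ax-Schanuel theorem, with derivatives, for the
Riemann-Hilbert correspondence of $X$ in every rank. In rank at least two it
applies to all intersections passing through a very general point.
No genericity is required of $X$.

In rank one, Simpson \cite{S93} showed that bi-algebraic subvarieties are cosets
(see also Oswal \cite{O}). Pila and Tsimerman \cite[Theorems 4.1, 4.3]{PT} derived
this from an Ax-Schanuel inequality for a biholomorphic isomorphism between a
``disjoint pair'' of commutative algebraic groups. They call their inequality weak,
and leave open which defect $\delta$ would make it an equality.
We determine the defect, remove the disjointness, and pass to higher rank,
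where the moduli spaces are no longer groups.

Write $M^n_\dR$ and $M^n_B$ for the moduli spaces of {\it irreducible\/} flat
connections and local systems of rank $n$ on $X$, and
$$
\Gamma^n\subset M^n_\dR\times M^n_B
$$
for the graph of the Riemann-Hilbert biholomorphism $\rihi$.
The subspaces with trivial determinant are denoted $M_\dR$ and $M_B$.
They have dimension
$$
m=(n^2-1)(2g-2).
$$
A {\it coset\/} is a translate of a connected algebraic subgroup, and $\Zcl$ denotes
Zariski closure. A {\it locus\/} in a complex manifold is an irreducible analytic
subset of an open set. A {\it thin\/} set is a countable union of
nowhere dense closed analytic subsets.

\head{1.1. Definition.}
Let $\Theta$ be a closed connected analytic subgroup of a commutative algebraic
group $G$. For a coset $H\subset G$ put
$$
\delta_\Theta(H)=\dim H-\dim(\Lie H\cap\Lie\Theta).
$$

For $G=M^1_\dR\times M^1_B$ and $\Theta=\Gamma^1$, every coset is a product
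$R'\times S'$ (see \cite{PT}), and $\delta_\Theta$ is the dimension of
$\Lie R'+\Lie S'\subset H^1(X,\C)$.

\head{1.2. Definition.}
Let $U\subset\Gamma^n$ be a locus and $H$ the smallest coset containing
$\det U\subset\Gamma^1$. Put $\delta(U)=\delta_{\Gamma^1}(H)$ if the associated
projective local system is constant on $U$, and
$\delta(U)=\delta_{\Gamma^1}(H)+m$ otherwise.

\medbreak

The main result is Theorem 5.1. Without derivatives it gives the following.

\head{1.3. Theorem.}
{\it For every $X$ and every $n\ge1$ there is a thin set $E\subset\Gamma^n$, empty
if $n=1$, with the following property. If $Z\subset M^n_\dR\times M^n_B$ is any
algebraic subvariety and $U\not\subset E$ is an irreducible component of
$Z\cap\Gamma^n$, then
$$
\dim Z\ \ge\ \dim\Zcl(U)\ =\ \dim U+\delta(U).
$$}

We use $\rihi$ to view $E$ in either moduli space. Here is the resulting
``Ax-Lindemann'' statement.

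\head{1.4. Corollary.}
{\it Let $V\subset M_\dR$ be an irreducible algebraic subvariety of positive
dimension, not contained in $E$. Then the graph of $\rihi|_V$ is Zariski dense in
$V\times M_B$. The same holds with the two sides exchanged.
In particular, $E$ contains every strict irreducible bi-algebraic subvariety of
$M_\dR$ of positive dimension.}

\head{Proof of Corollary 1.4.}
Take $Z=V\times M_B$. The graph $U=Z\cap\Gamma^n$ has $\delta(U)=m$, so
$\dim\Zcl(U)=\dim Z$. The other side is symmetric. \qed

\medbreak

In rank one the proof rests on the differential equations of $\rihi$. In higher rank
it rests on there being as few of them as possible.
The map $\rihi:M_\dR\to M_B$ is symplectic. Let $J_k$ be the variety of $k$-jets of
local symplectic maps from $M_\dR$ to $M_B$, and $\Gamma_k\subset J_k$ the set of
$k$-jets of $\rihi$.

\head{1.5. Theorem.}
{\it For every $X$, $n\ge2$ and $k\ge0$, the set $\Gamma_k$ is Zariski dense
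in $J_k$.}

\medbreak

Thus all algebraic differential equations for $\rihi$ follow from its being
symplectic. To prove this we follow a line of opers to infinity in the direction of a
Jenkins-Strebel differential. One exponential factor of the monodromy is then
transcendental over all the others, which makes $\Zcl(\Gamma_k)$ invariant under a
twist flow (\S3). These flows generate all Hamiltonian vector fields to any
finite order (\S2). In \S4 we pass from density to Ax-Schanuel.

The rank one case of Theorem 1.3, and its extension to any pair $\Theta\subset G$,
follow from a theorem of Ax \cite[Theorem 1]{A72}. What is new is the case $n\ge2$.
The closest earlier result known to us there is that of Dumas and Kent \cite{DK}:
$\SL_2$-opers have Zariski dense image in $M_B$.
The use of asymptotics to prove transcendence of $\rihi$ goes back to
Simpson \cite{S90}, and the idea that exponential factors produce symmetries is
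that of Ramis's exponential torus \cite{MR}. A relative of Theorem 1.5, for a moving
four-punctured sphere, is due to Cantat and Loray \cite{CL}.
In \S4 we adapt Ax's argument with Lie derivatives \cite{A71}. The principle that
generic jets force proper intersections is familiar from Tougeron \cite{T}
and Wilkie \cite{W}.

For $n\ge2$ some exceptional set is necessary. One would like to describe it by
bi-algebraic subvarieties, and we do not achieve this; see \S6.

\section{Jets and twist flows}

In \S\S2--5 we take $n\ge2$. The variety ${\rm Hom}(\pi_1X,\SL_n)$ is
irreducible \cite{RBC}. The varieties $M_\dR$ and $M_B$ are smooth and irreducible
(see \cite{S94}). The trace pairing on first cohomology gives algebraic symplectic
forms on them \cite{G84}, which we normalize to correspond under $\rihi$.

By Darboux's theorem, $J_k$ is a smooth irreducible variety, fibred over
$J_0=M_\dR\times M_B$. Let $\cO_p$ be the ring of holomorphic germs at $p\in M_B$,
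with maximal ideal $\fm$. The Hamiltonian flow of $f\in\cO_p$ acts on jets by
composition, and so gives a vector field $\xi_f$ on $J_k$ near the points above $p$.
At each such point, $f\mapsto\xi_f$ induces an isomorphism
\begin{equation}\label{vert}
\cO_p/(\C+\fm^{k+2})\ \cong\ \ker\big(TJ_k\to TM_\dR\big).
\end{equation}
In particular $\Gamma_k$ has codimension
$$
d_k=\binom{m+k+1}{m}-1,\qquad d_0=m.
$$

Let $\gamma$ be an oriented non-separating simple closed curve on $X$. Near a point
where its monodromy has distinct eigenvalues $a_1,\dots,a_n$, consider
$f=\sum c_j\log a_j$ with $\sum c_j=0$. We use two facts due to Goldman \cite{G86},
each up to a non-zero normalizing constant. First, the flow of $f$ is the
{\it twist flow\/}: cut the local system along $\gamma$ and reglue by $e^{sc_j}$ on
the $j$th eigenline. Second, if $f'$ is such a function for a curve crossing
$\gamma$ once, then
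\begin{equation}\label{bracket}
\{f,f'\}=\tr(cc'),
\end{equation}
where $c$ acts by $c_j$ on the $j$th eigenline at the crossing, and similarly $c'$.

Call $p\in M_B$ {\it generic\/} if it is the class of a point $\rho$ of
${\rm Hom}(\pi_1X,\SL_n)$ which is generic over $\Q$. Two simple loops $\gamma,\beta$
crossing once extend to a standard system of generators, on which
$(A,B,B,A,1,\dots,1)$ defines a representation for any $A,B$. Hence
$(\rho(\gamma),\rho(\beta))$ is then generic in $\SL_n^2$ over $\Q$.

For generic $p$, let $\fs\subset\cO_p$ be the span of the constants and of the
logarithms of the eigenvalues of all non-separating simple closed curves.
Let $\fg$ be the Lie algebra generated by $\fs$ under the Poisson bracket.
A {\it root covector\/} is an element $d\log(a_i/a_j)\in T^*_pM_B$, $i\neq j$,
attached to such a curve.

\head{2.1. Lemma.}
{\it If $\eta$ is a root covector and $j\ge1$, then $\fs\cap\fm^j$ contains an
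element with leading term $\eta^j$.}

\head{Proof.}
Say $\eta=d\ell$, where $\ell\in\fm$ is $\log(a_2/a_1)$ minus a constant, for the
curve $\gamma$. The assertion concerns only Taylor coefficients of functions
algebraic over $\Q(M_B)$, so it is invariant under ${\rm Aut}(\C)$. As
$a_1,\dots,a_{n-1}$ take algebraically independent values at $p$, we may assume
$|a_1|>\dots>|a_n|$ there.

Let $\beta$ cross $\gamma$ once. Near $p$ write the two monodromies as
$A=\diag(a_i)$ and $B$. For small $s_i$, the matrix $B\diag(1,s_2,\dots,s_n)$ has an
eigenvalue with logarithm
$$
\log B_{11}+\sum_{i\ge2}\frac{B_{1i}B_{i1}}{B_{11}^2}\,s_i+O(|s|^2).
$$
The curves $\beta\gamma^k$ are simple and non-separating. Take $s_i=(a_i/a_1)^k$, and
put $r=(a_2/a_1)(p)$ and $b=B_{12}B_{21}/B_{11}^2$, a unit. For large $k$ we find
that $\fs$ contains a function
$$
\log B_{11}+r^k\,b\,e^{k\ell}+O(r_0^k),\qquad r_0<|r|<1,
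$$
the estimate being uniform on a small neighbourhood of $p$.

Let $\mu$ be a linear form on $\cO_p/\fm^{j+1}$ vanishing on $\fs$. Then
$\mu(be^{k\ell})$ is a polynomial in $k$. Letting $k\to\infty$ shows first that
$\mu(\log B_{11})=0$, and then that this polynomial is zero. So $\mu(b\ell^j)=0$.
Therefore $b\ell^j\in\fs+\fm^{j+1}$. \qed

\medbreak

Expansions of the eigenvalues of $BA^k$ are also used in the work of Bridgeman,
Canary and Labourie \cite{BCL} on simple length rigidity, to which the next lemma
is close.

\head{2.2. Lemma.}
{\it The root covectors span $T^*_pM_B$.}

\head{Proof.}
Consider a first order deformation of $\rho$ in which the eigenvalues of all
non-separating simple closed curves are stationary. We must show it is a conjugation.

First restrict it to $\gamma,\beta$ as above. After conjugation $A$ is constant and
diagonal. Its powers are Zariski dense in the diagonal torus of $\SL_n$, so the
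characteristic polynomial of $Bs$ is stationary for every diagonal $s$. Hence the
principal minors of $B$ are stationary, and so are
$$
B_{ii},\qquad B_{ij}B_{ji},\qquad B_{ij}B_{jl}B_{li}+B_{il}B_{lj}B_{ji}
$$
for distinct $i,j,l$. The last two summands are unequal and have stationary product,
so each is stationary. It follows that $\dot B_{ij}/B_{ij}=v_i-v_j$ for some numbers
$v_i$. Thus the deformation is a conjugation on $\langle\gamma,\beta\rangle$.

Now take standard generators $\alpha_i,\beta_i$, lying in one-holed tori which meet
only at the base point and have boundaries $\sigma_i=[\alpha_i,\beta_i]$. On the
$i$th torus the deformation is conjugation by some $Y_i\in\mathfrak{sl}_n$. For one
choice of sign, $\alpha_i\beta_{i+1}^{\pm1}$ is represented by a non-separating simple
curve. By Dehn twisting, so is $\nu\nu'$ whenever
$$
\nu=\sigma_i^k\alpha_i\sigma_i^{-k},\qquad
\nu'=\sigma_{i+1}^l\beta_{i+1}^{\pm1}\sigma_{i+1}^{-l},\qquad k,l\in\Z.
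$$
Stationarity of its trace says that
$\tr\big((Y_i-Y_{i+1})[\rho(\nu),\rho(\nu')]\big)=0$, with the Lie bracket.
To get $Y_i=Y_{i+1}$ it suffices that these brackets span $\mathfrak{sl}_n$.
This is a Zariski open condition over $\Q$, so we may check it at any one
representation.

Send $(\alpha_i,\beta_i,\alpha_{i+1},\beta_{i+1})$ to $(A,B,B,A)$ and the other
generators to $1$. Put $Q=ABA^{-1}B^{-1}$. Among pairs for which $Q$ has distinct
eigenvalues $q_r$, consider two Zariski open conditions:
\begin{enumerate}
\item[(a)] the ratios $q_r/q_s$, $r\ne s$, are distinct;
\item[(b)] in an eigenbasis of $Q$, no entry of $A$ or $A^{-1}$ vanishes, and the
diagonal entries of $A$ are distinct.
\end{enumerate}
Condition (a) can be met, as every diagonal element of $\SL_n$ is a commutator. For
(b), take a general
$A_0=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2$ and
$Q_0=\diag(a/d,d/a)$. Then $Q_0^{-1}A_0$ has the trace of $A_0$, so equals
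$B_0A_0B_0^{-1}$ for some $B_0$. The $(n-1)$st symmetric powers of $A_0,B_0$
satisfy (b), since matrix coefficients of an irreducible representation are linearly
independent. So (a) and (b) can be met together.

By Vandermonde, the span of the $\rho(\nu)$ then contains the diagonal part of $A$
and all elementary matrices $e_{rs}$, $r\neq s$. The span of the $\rho(\nu')$ also
contains these $e_{rs}$. The brackets therefore span $\mathfrak{sl}_n$. \qed

\head{2.3. Proposition.}
{\it For generic $p$, the map $\fg\to\cO_p/\fm^N$ is onto for every $N$.}

\head{Proof.}
Let $\fg_j\subset\Sym^jT^*_p$ be the image of $\fg\cap\fm^j$ in $\fm^j/\fm^{j+1}$.
Then $\{\fg_2,\fg_j\}\subset\fg_j$, and $\eta^j\in\fg_j$ for every root covector
$\eta$, by Lemma 2.1.

Join two root covectors by an edge if their bracket is non-zero. By \eqref{bracket}
and genericity, they are joined whenever their curves cross once. Any two
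non-separating curves are linked by a chain of curves with consecutive members
crossing once \cite[\S4.1]{FM}. So the graph is connected.

If $\eta',\eta''$ are joined, then $\eta'\eta''\in\fg_2$, being a multiple of
$\{\eta'^2,\eta''^2\}$. If also $\eta\eta'\in\fg_2$, then
$$
\{\eta\eta',\eta''^2\}=2\{\eta',\eta''\}\,\eta\eta''+2\{\eta,\eta''\}\,\eta'\eta''
$$
shows that $\eta\eta''\in\fg_2$. Hence $\fg_2$ contains all products of two root
covectors, and by Lemma 2.2 it is the full symplectic Lie algebra $\Sym^2T_p^*$.
This acts irreducibly on $\Sym^jT^*_p$, and $\fg_j\neq0$. So
$\fg_j=\Sym^jT^*_p$ for all $j$. \qed

\section{The differential equations of the correspondence}

Call a holomorphic function $f$ on some half-plane ${\rm Re}\,\lambda>c>0$
{\it moderate\/} if
$$
\log|f(\lambda)|\le C\big({\rm Re}\,\lambda+|\lambda|^\kappa\big)
$$
for some $C$ and some $0<\kappa<1$. Allowing $c$ to increase, these functions form a
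ring $\cB$ containing $\C(\lambda)$.

\head{3.1. Lemma.}
{\it For $h>0$, the function $w=e^{ih\lambda/2}$ is transcendental over $\cB$.}

\head{Proof.}
Suppose $\sum_{j\ge0}f_jw^j=0$ with $f_j\in\cB$ and $f_0\ne0$. After multiplying by
$\exp(-C'(\lambda+\lambda^\kappa))$, all the $f_j$ are bounded. Then $f_0$ decays
exponentially along the upper half of a vertical line. This is impossible, since a
non-zero bounded holomorphic function on a half-plane has
$\int\log|f_0(c+iy)|\,dy/(1+y^2)>-\infty$ (see \cite[Ch.~III]{Ko}). \qed

\medbreak

Put $\Delta=\diag(n-1,n-3,\dots,1-n)$. Let $\cA=\C[t_1,\dots,t_m]/(t)^N$, with a
Banach algebra norm. We write $\diag(Y)$ for the diagonal part of a matrix $Y$.

\head{3.2. Lemma.}
{\it Consider an integrable system $d\Psi=(\lambda\Delta\,d\zeta+R)\Psi$ on a
horizontal strip in $\C$, where $R$ is a smooth $1$-form with values in $M_n(\cA)$,
of period $1$, and $\|R\|\le r$. Suppose ${\rm Re}\,\lambda$ is large in terms of
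$r$, $n$ and $\cA$. Then there is a smooth periodic matrix $\Phi$, with diagonal
entries $1$ and $\|\Phi-I\|\le1/2$, such that $\Psi=\Phi\tilde\Psi$ transforms the
system into
$$
d\tilde\Psi=\big(\lambda\Delta\,d\zeta+\diag(R\Phi)\big)\tilde\Psi.
$$
The columns of $\Phi$ are eigenvectors of the monodromy, with eigenvalues
$\exp(\lambda\Delta_{jj}+O(r))$.}

\head{Proof.}
On a horizontal line, with $R_1$ the coefficient of $R$ along it, we need
$$
\Phi'-\lambda[\Delta,\Phi]=R_1\Phi-\Phi\diag(R_1\Phi).
$$
Both sides have zero diagonal. On the $(i,j)$ entry, $i\ne j$, the operator on the
left is invertible on periodic functions, with inverse of supremum norm at most
$1/(2\,{\rm Re}\,\lambda)$. So the contraction principle gives a periodic solution
near $I$. Its columns are eigenvectors as stated. The differences of the eigenvalues
are units of $\cA$, so these normalized eigenvectors vary smoothly on the strip.

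By integrability, transport in any direction preserves the eigenlines. Hence
$(\lambda\Delta\,d\zeta+R)\Phi-d\Phi=\Phi\Lambda$ for a diagonal $1$-form $\Lambda$.
Comparing diagonal entries gives $\Lambda=\lambda\Delta\,d\zeta+\diag(R\Phi)$. \qed

\medbreak

Let $W_k=\Zcl(\Gamma_k)\subset J_k$. It is irreducible.

\head{3.3. Proposition.}
{\it Let $a_1,\dots,a_n$ be the eigenvalues of a non-separating simple closed curve
$\gamma$. At every point of $\Gamma_k$ where they are distinct, each $\xi_{\log a_j}$
lies in the Zariski tangent space of $W_k$.}

\head{Proof.}
\step{Step 1: a line of opers.}
By the theorem of Jenkins and Strebel \cite[\S21]{St}, $X$ carries a holomorphic
quadratic differential $q$ whose closed horizontal trajectories form a single
cylinder with core $\gamma$, the complement being a finite graph $\Sigma$ of
horizontal segments. After scaling,
$$
X\setminus\Sigma=\{0<{\rm Im}\,\zeta<h\}/\Z,\qquad q=d\zeta^2.
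$$
Let $\beta$ be the vertical segment from $0$ to $ih$, and count its ends as vertices
of $\Sigma$. The complement of $\Sigma\cup\beta$ is a disc.

Fix a projective structure and a theta characteristic on $X$. In projective
coordinates, the equation
$$
\psi''=\lambda^2q\,\psi
$$
for sections of $\Omega_X^{-1/2}$ defines an $\SL_2$-connection on their bundle of
$1$-jets. Its monodromy lifts the holonomy of a projective structure, so it is
non-elementary \cite{GKM} and hence Zariski dense in $\SL_2$. Its $(n-1)$st symmetric
power $(\cE,\nabla_\lambda)$ is thus irreducible, and we get a morphism from the
$\lambda$-line to $M_\dR$. Choose an affine open $M^\circ\subset M_\dR$ meeting its
image, with \'etale coordinates $x=(x_1,\dots,x_m)$. Denote the point $\nabla_\lambda$
by $x(\lambda)$.

\step{Step 2: its formal neighbourhood.}
Fix $N>k$. The point $x(\lambda)+t$ of $M^\circ$, with values in
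$\cA\otimes\C(\lambda)$, is represented by a deformation of $(\cE,\nabla_\lambda)$
over that ring. Indeed the fine moduli space of framed irreducible connections is
smooth over the coarse one \cite{S94}.

Cover $X$ by two affine open sets. On each, the deformation of $\cE$ is trivial, and
the transition matrix $\tau$ is the identity modulo $(t)$. Using
$\exp(\chi\log\tau)$, with a fixed smooth cut-off function $\chi$, we trivialize the
deformation as a smooth bundle. It becomes a flat connection $\nabla_\lambda+B$ on
$\cE\otimes\cA$. Here $B$ is a finite sum of terms $t^\alpha f(\lambda)B'$, where
$\alpha\ne0$, $f$ is rational, and $B'$ is a smooth ${\rm End}(\cE)$-valued $1$-form
on $X$ independent of $\lambda$. The monodromy of $\nabla_\lambda+B$ is the Taylor
expansion of $\rihi$ at $x(\lambda)$, modulo $(t)^N$.

The substitution $t\mapsto\lambda^{-L}t$ is an automorphism of $\cB\otimes\cA$. In
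Step 3 we may therefore assume $B=O(|\lambda|^{-L'})$, with $L'$ as large as we wish.

\step{Step 3: transport.}
Put $\epsilon=|\lambda|^{-1/2}$, and consider the strip
$\epsilon\le{\rm Im}\,\zeta\le h-\epsilon$. In the coordinate $\zeta$ the equation
reads $\psi''=(\lambda^2+q_0(\zeta))\psi$, where $q_0$ is a constant multiple of the
Schwarzian derivative of a projective coordinate. Near a zero $\zeta_*$ of $q$ of
order $e$, that coordinate is a locally invertible holomorphic function of
$(\zeta-\zeta_*)^{2/(e+2)}$. So $q_0=O(\epsilon^{-2})=O(|\lambda|)$ on the strip.
The vector $(\psi+\psi'/\lambda,\ \psi-\psi'/\lambda)$ thus satisfies a system with
matrix
$$
\lambda\diag(1,-1)+O(q_0/\lambda)=\lambda\diag(1,-1)+O(1).
$$
The corresponding frame of $\cE$ is periodic up to sign. On the strip it differs from
fixed local frames by matrices which, with their inverses, are bounded by a power of
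$|\lambda|$; the same is true of the changes of coordinate. So $B$ contributes
$O(1)$. Lemma 3.2 therefore applies to $\nabla_\lambda+B$ on a half-plane
${\rm Re}\,\lambda>c$, with $r$ independent of $\lambda$.

In a fixed projective chart, the system for $(\psi,\psi'/\lambda)$ has coefficients
$O(|\lambda|)$. A vertical segment of flat length $\epsilon$ starting at a vertex of
$\Sigma$ has length $O(\epsilon^{1/(2g-1)})$ in such a chart, since $e\le4g-4$.
By Gr\"onwall's inequality, transport along it has norm at most
\begin{equation}\label{collar}
\exp\big(C|\lambda|^\kappa\big),\qquad \kappa=1-\frac1{4g-2}.
\end{equation}

Fix frames of $\cE$ at the vertices. Each edge of $\Sigma$ is homotopic to a path made
of two such vertical segments and a horizontal segment, of length at most $1$, in the
strip. On the horizontal part, transport has norm at most $\exp(C\,{\rm Re}\,\lambda)$
by Lemma 3.2. Hence transport along any edge of $\Sigma$, in either direction, has
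entries in $\cB\otimes\cA$.

Split $\beta$ at $\zeta_0=ih/2$, and let $T_-,T_+$ be the transports along its lower
and upper halves. With $w=e^{ih\lambda/2}$, put
$$
b_-=w^{-\Delta}\,\Phi(\zeta_0)^{-1}\,T_-,\qquad b_+=T_+\,\Phi(\zeta_0)\,w^{-\Delta}.
$$
These are holomorphic in $\lambda$, because the columns of $\Phi(\zeta_0)$ are
normalized eigenvectors of the monodromy. In the frame $\Phi$, transport along the part
of either half lying in the strip is the diagonal matrix
$$
\exp\big(i\lambda(h/2-\epsilon)\Delta+O(1)\big)=w^\Delta\exp\big(O(|\lambda|^{1/2})\big).
$$
With \eqref{collar}, this shows that $b_\pm$ and their inverses have entries in
$\cB\otimes\cA$. The transport along $\beta$ is
\begin{equation}\label{cross}
b_+\,w^{2\Delta}\,b_-.
\end{equation}

\step{Step 4: rescaling $w$.}
Every loop in $X$ is homotopic to an edge path in $\Sigma\cup\beta$. So, for a trace
function $f$ on $M_B$, the Taylor expansion of $f\circ\rihi$ at $x(\lambda)$ is
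$F(w)$, where $F$ is the Laurent polynomial over $\cB\otimes\cA$ obtained by treating
$w$ in \eqref{cross} as a variable. Replacing $w$ by $e^sw$ in \eqref{cross} inserts,
at $\zeta_0$, the factor $e^{2s\Delta_{jj}}$ on the $j$th eigenline of $\gamma$.
Thus $F(e^sw)$ is the Taylor expansion of $f\circ{\rm tw}_s\circ\rihi$, where
${\rm tw}_s$ is the twist flow of
$$
\ell=2\sum_j\Delta_{jj}\log a_j,
$$
the eigenvalues being ordered by decreasing modulus.

Choose trace functions $f_i$ embedding $M_B$ in an affine space. Over $M^\circ$, the
variety $W_k$ is defined by polynomials $P$ in the derivatives $\partial^\alpha f_i$,
$|\alpha|\le k$, with coefficients regular on $M^\circ$. For any such $P$ vanishing
on $W_k$,
$$
P\big(x(\lambda)+t,\ \partial_t^\alpha F_i(w)\big)\equiv0\pmod{(t)^{N-k}}.
$$
The coefficient of each monomial in $t$ is a Laurent polynomial in $w$ over $\cB$. By
Lemma 3.1 the congruence persists when $w$ is replaced by $e^sw$. Differentiating at
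$s=0$, we find that the restriction of $\xi_\ell(P)$ to $\Gamma_k$ vanishes to order
at least $N-k$ at $x(\lambda)$, for ${\rm Re}\,\lambda$ large. By analytic
continuation in $\lambda$ this holds on a half-plane independent of $N$. As $N$ is
arbitrary, $\xi_\ell(P)$ vanishes on an open subset of $\Gamma_k$.

Finally, the covering which orders the eigenvalues of $\gamma$, over the part of $M_B$
where they are distinct, is connected. This is already seen on the irreducible
representations $(A,B,B,A,1,\dots,1)$. By analytic continuation, $\xi_\ell$ is tangent
to $W_k$ along $\Gamma_k$ wherever it is defined, for every ordering. The permutations
of $\Delta$ span the traceless diagonal matrices, and $\sum\log a_j$ is constant.
The proposition follows. \qed

\head{Proof of Theorem 1.5.}
Generic points are dense in $M_B$, so we can choose $z\in\Gamma_k$ which is smooth on
$W_k$ and lies above a generic $p$. Let $f\in\fs$, and let $P$ be a local equation of
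$W_k$. Near $z$, the function $\xi_f(P)|_{W_k}$ is algebraic over $\C(W_k)$, and it
vanishes on $\Gamma_k$ by Proposition 3.3. Every open piece of $\Gamma_k$ is Zariski
dense in $W_k$. So the constant term of its minimal polynomial is zero, and the function
itself is zero.

Thus $\xi_f$ is tangent to $W_k$ on a neighbourhood of $z$ in $W_k$. This property
passes to brackets, so holds for all $f\in\fg$. By Proposition 2.3 and \eqref{vert},
$T_zW_k$ contains the tangent space to the fibre of $J_k\to M_\dR$. It also contains
the complement $T_z\Gamma_k$. Hence $W_k=J_k$. \qed

\section{Ax-Schanuel in a differential field}

Choose \'etale coordinates $x$ and $y$ on Zariski open subsets of $M_\dR$ and $M_B$.
Fix a countable algebraically closed field $F\subset\C$ over which these varieties,
their symplectic forms and the coordinates are defined. On the jet spaces we have the
functions $y_{i,\alpha}=\partial^\alpha y_i/\partial x^\alpha$ and the
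{\it contact forms}
$$
\theta_{i,\alpha}=dy_{i,\alpha}-\sum_jy_{i,\alpha+e_j}\,dx_j.
$$

Let $K$ be a field with derivations $D_1,\dots,D_r$, whose constant field $C$ is
algebraically closed and contains $F$. The {\it rank\/} of a tuple is the rank of its
Jacobian matrix, and $\trd$ is transcendence degree over $C$. Let $z=(z_k)$ be a
compatible sequence of points $z_k\in J_k(K)$. We call $z$ {\it $F$-generic\/} if no
$z_k$ lies on a strict subvariety defined over $F$. We call it {\it horizontal\/} if
its contact forms vanish on every $D_l$.

For $F$-generic $z$, let $\cC_k\subset\Omega_{K/F}$ be the $K$-span of the
$\theta_{i,\alpha}$ with $|\alpha|\le k$, and put $\cC=\bigcup\cC_k$. The Lie
derivative along a derivation $D$ is given by $L_D(a\,db)=Da\,db+a\,d(Db)$.

\head{4.1. Lemma.}
{\it Let $z$ be $F$-generic and horizontal, and let $D$ be one of the $D_l$ with
$Dx\ne0$. Then $\dim\cC_k=d_k$. The space $\cC$ is stable under $L_D$, but no non-zero
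finite-dimensional subspace of it is.}

\head{Proof.}
First work at the jet of a symplectic germ $\varphi$ at a complex point $a\in M_\dR$.
The $\theta_{i,\alpha}$ with $|\alpha|\le k$ span the forms on $TJ_k$ which vanish
along the section defined by $\varphi$. By \eqref{vert}, transported by $\varphi$,
their span is dual to $\fm_a/\fm_a^{k+2}$. Up to a common sign, the pairing is
$$
\langle\theta_{i,\alpha},f\rangle=\partial^\alpha\{f,y_i\circ\varphi\}(a).
$$
Let $v_i$ be the value at $a$ of the vector field $\{\,\cdot\,,y_i\circ\varphi\}$. It
is a linear form in $\partial_1,\dots,\partial_m$, depending rationally on the $1$-jet
of $\varphi$. For $|\alpha|=k$ and $f\in\fm_a^{k+1}$, the pairing is
$(\partial^\alpha v_if)(a)$.

This holds in particular at a complex jet which is generic over $F$. Since
$\Omega_{F(z)/F}\otimes K\to\Omega_{K/F}$ is injective, we get $\dim\cC_k=d_k$ and
isomorphisms
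$$
\cC_k/\cC_{k-1}\ \cong\ K[\partial_1,\dots,\partial_m]_{k+1},\qquad
\theta_{i,\alpha}\mapsto\partial^\alpha v_i,
$$
onto the homogeneous polynomials of degree $k+1$. Here $\cC_{-1}=0$.

Horizontality gives, by direct calculation,
$$
L_D\theta_{i,\alpha}=\sum_j(Dx_j)\,\theta_{i,\alpha+e_j}.
$$
So $L_D$ acts on the graded pieces as multiplication by the non-zero linear form
$\sum(Dx_j)\partial_j$. It therefore maps $\cC_k\setminus\cC_{k-1}$ into
$\cC_{k+1}\setminus\cC_k$, and the iterates of any non-zero element are linearly
independent. \qed

\medbreak

Let $\Theta\subset G$ be as in Definition 1.1, and suppose $\C\subset C$. As in
\cite{PT}, we regard $\Theta$ as a differential algebraic group: $\Theta(K)$ consists
of the $u\in G(K)$ whose logarithmic derivatives lie in $\Lie\Theta\otimes K$.

\head{4.2. Theorem.}
{\it Let $u\in\Theta(K)$, and let $H$ be the smallest coset over $C$ with
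$u\in H(K)$. Then
$$
\trd(u)\ge\rank(u)+\delta_\Theta(H).
$$
If $z$ is $F$-generic and horizontal, and $x(z)$ is not constant, then for all $k$
$$
\trd(z_k,u)\ge\rank(z_k,u)+d_k+\delta_\Theta(H).
$$}

\head{Proof.}
The first part is Ax's argument. Let $\mathcal I\subset\Omega_{K/C}$ be spanned by the
pull-backs $u^*\omega$ of the invariant forms on $G$, over $C$, that vanish on
$\Lie\Theta$. These are closed and vanish on each $D_l$, so they are killed by each
$L_{D_l}$. Applying the $L_{D_l}$ to a minimal $K$-linear relation among them, with one
coefficient equal to $1$, shows that its coefficients are constant.

If $u^*\omega=0$, then $\omega$ vanishes along the Zariski closure $Y$ of $u$ over $C$.
For large $N$ the alternating sum maps $Y^{2N}$ onto the group underlying $H$, so
$\omega$ vanishes on $\Lie H$. The converse is clear. Hence
$\dim\mathcal I=\delta_\Theta(H)$.

Now choose $D$ as in Lemma 4.1. For constants $c_1,\dots,c_e$, the span of the $dc_j$
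in $\Omega_{K/F}$ is finite-dimensional and $L_D$-stable. By the lemma it meets $\cC$
trivially. Such spans exhaust the kernel of $\Omega_{K/F}\to\Omega_{K/C}$, so $\cC$
embeds in $\Omega_{K/C}$, compatibly with $L_D$. A second application of the lemma
gives $\cC\cap\mathcal I=0$.

The differentials of the elements of $C(z_k,u)$ span a subspace of $\Omega_{K/C}$ of
dimension $\trd(z_k,u)$. Evaluation on $D_1,\dots,D_r$ has rank $\rank(z_k,u)$ on this
subspace, and its kernel contains $\cC_k\oplus\mathcal I$. This proves the second
inequality. The first is the same count with $\mathcal I$ alone. \qed

\section{Main Theorem}

Let $E_0\subset M_\dR$ be the set of points at which some jet of $\rihi$ lies on a
strict subvariety of $J_k$ defined over $F$. There are countably many such
subvarieties, so $E_0$ is thin by Theorem 1.5. It does not depend on any of the data
in the next statement.

\head{5.1. Theorem.} (Sharp Ax-Schanuel with derivatives)
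{\it Let $\Theta$ be a closed connected analytic subgroup of a commutative algebraic
group $G$, and let $k\ge0$. Let $U\subset\Gamma_k\times\Theta$ be a locus, $U'$ its
image in $M_\dR$, and $H$ the smallest coset containing its image in $G$.
If $U'$ is not a point and $U'\not\subset E_0$, then
$$
\dim\Zcl(U)\ge\dim U+d_k+\delta_\Theta(H).
$$
If $U'$ is a point, the same holds with $d_k$ omitted. In both cases equality holds
when $U$ is an irreducible component of $Z\cap(\Gamma_k\times\Theta)$ for an algebraic
subvariety $Z\subset J_k\times G$.}

\head{Proof.}
Parametrize an open piece of the smooth part of $U$ by a polydisc, and let $K$ be its
field of meromorphic functions, with the partial derivatives. We obtain
$u\in\Theta(K)$, and the jets of $\rihi$ give a sequence $z$, with
$$
\trd(z_k,u)=\dim\Zcl(U),\qquad\rank(z_k,u)=\dim U.
$$
In the first case $z$ is $F$-generic, since $U$ is irreducible and has a point not
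above $E_0$. It is horizontal by the chain rule, and $x(z)$ is not constant.
So the inequalities are those of Theorem 4.2.

Suppose $U$ is a component of $Z\cap(\Gamma_k\times\Theta)$. Then it is a component of
the intersection of $\Zcl(U)$ with $\Gamma_k\times(\Theta\cap H)$ inside the smooth
variety $J_k\times H$. That submanifold has codimension $d_k+\delta_\Theta(H)$, which
gives the reverse inequality. If $U'$ is a point, work inside $\{z_k\}\times H$
instead. \qed

\medbreak

The case where $U'$ is a point concerns $G$ alone, and contains
\cite[Theorem 4.3]{PT}. There $\Theta$ is the graph of an isomorphism
$\theta:R\to S$, and disjointness makes $H$ a product $R'\times S'$. Identifying the Lie
algebras by $\theta$,
$$
\delta_\Theta(H)=\dim(\Lie R'+\Lie S')\ge\max(\dim R',\dim S').
$$
The defect in \cite{PT} is the larger of the dimensions of certain subquotients of
$R'$ and $S'$ without vectorial quotients, so it is at most this maximum. In the same
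way Theorem 4.2 contains \cite[Theorem 4.1]{PT}.

The gain can be strict. Let $A$ be an elliptic curve, $A^\natural\supset\mathbb G_a$ its
universal vectorial extension, and $\theta:A^\natural\to(\C^\times)^2$ the
Riemann-Hilbert isomorphism. Take the graph of $\theta\times\theta$ over
$\theta^{-1}(\C^\times\times1)\times\mathbb G_a$. Then
$R'=A^\natural\times\mathbb G_a$ and $S'\cong(\C^\times)^3$. The true defect is $4$,
while that of \cite{PT} is $3$.

\section{Proof of Theorem 1.3}

\noindent{\bf Proof of Theorem 1.3.}
Take $G=M^1_\dR\times M^1_B$ and $\Theta=\Gamma^1$. For $n=1$ the theorem is the case of
Theorem 5.1 concerning $G$ alone. Let $n\ge2$.

On either side, the tensor product map $M\times M^1\to M^n$ is the pull-back of the
$n$th power map of $M^1$ along $\det$. So it is algebraic, finite and \'etale.
We get a finite \'etale map
$$
\pi:J_0\times G\to M^n_\dR\times M^n_B,
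$$
which restricts to a finite covering $\Gamma_0\times\Theta\to\Gamma^n$.
Let $E$ be the image of the part of $\Gamma_0\times\Theta$ above $E_0$. It is thin.

Let $\tilde U$ be a component of the preimage of $U$ in $\Gamma_0\times\Theta$. It maps
onto $U$, so does not lie above $E_0$, and it is a component of
$\pi^{-1}(Z)\cap(\Gamma_0\times\Theta)$. Passing to $\tilde U$ changes neither the
dimension nor that of the Zariski closure. The image of $\tilde U$ in $M_\dR$ is a point
exactly when the projective local system is constant on $U$. The smallest coset
containing its image in $G$ has the same Lie algebra as the one containing $\det U$.
Now apply Theorem 5.1 with $k=0$. \qed

\medbreak

For $n\ge2$ the set $E$ cannot be empty. Take a connected cyclic \'etale cover of $X$ of
degree $n$. The direct images of rank one local systems which are irreducible and have
trivial determinant form a bi-algebraic subvariety of dimension $(n-1)(2g-2)<m$.
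By Corollary 1.4 it lies in $E$.

The statement one would most like, for trivial determinant, is that every component
$U$ of $Z\cap\Gamma_0$ with $\dim U>\max(0,\dim Z-m)$ lies in a strict bi-algebraic
subvariety. We have not proved this. We place all such components in one thin set, but
do not know that this set can be taken to be a union of strict algebraic subvarieties.

\section{A variant}

When $Z$ varies in an algebraic family, the countable union can be replaced by a single
closed set. The compactness argument is of the kind used by Kirby \cite{Ki}.

\head{7.1. Proposition.}
{\it Let $(Z_b)$ be an algebraic family of subvarieties of $J_k$, with base of finite
type. There is a strict closed analytic subset of $M_\dR$ containing the image of every
component $U$ of every $Z_b\cap\Gamma_k$ such that
$$
\dim U>\max(0,\ \dim Z_b-d_k).
$$}

\head{Proof.}
Enlarge $F$ so that the family is defined over it. Enumerate the strict
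$F$-subvarieties of all the $J_l$. Let $E_j$, $j\ge1$, be the set where a jet of $\rihi$
lies on one of the first $j$ of them. By Theorem 1.5 it is a strict closed analytic
subset.

Suppose no $E_j$ has the required property. Choose components
$U_j\subset Z_{b_j}\cap\Gamma_k$ satisfying the inequality and not lying above $E_j$.
Passing to a subsequence, we may assume that $\dim U_j=r>0$ and $\dim Z_{b_j}=e$ are
constant. Each $U_j$ gives a differential field and a sequence of jets, as in the proof
of Theorem 5.1. Take a non-principal ultraproduct $K$ of these fields. Its constant
field $C$ is an ultrapower of $\C$. The resulting sequence $z$ is $F$-generic and
horizontal, and $x(z)$ has rank $r$. Moreover $z_k\in Z_b(K)$ for a $C$-point $b$ with
$\dim Z_b=e$. Theorem 4.2, with $G$ trivial, gives $e\ge r+d_k$, a contradiction. \qed

\end{document}
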